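\documentclass[10pt,a4paper,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Aa}{\mathbf{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
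\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HHH}{H}

\title{Fano varieties without lines in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A long-standing question asks whether every smooth Fano variety of Picard number one contains a line, that is, whether its index equals its pseudoindex. We show that the answer is negative in every characteristic $p>0$: for each power $Q$ of $p$ we construct such varieties with index one and pseudoindex $Q$. They specialize to smooth Fano varieties of index $Q$. Hence the index is not constant in smooth families, which settles a question studied by Gounelas and Javanpeykar. The examples are inseparable quotients of weighted complete intersections, obtained from infinitesimal curves in a matrix algebra.
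\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Much of what we know about Fano varieties comes from their rational curves of small degree. Bend and break produces such curves, but it does not tell us how small their degree can be made. Let $X$ be a smooth Fano variety. Its \emph{index} is the largest integer dividing $-K_X$ in $\Pic(X)$, and its \emph{pseudoindex} is the least anticanonical degree of a rational curve on $X$. The index divides the pseudoindex, and $\PP^1\times\PP^2$ shows that they can differ. In Picard number one, a rational curve whose anticanonical degree equals the index is called a \emph{line}, and one asks whether lines always exist (see \cite[Section V.1]{Kollar96}). For complex threefolds they do, essentially by a theorem of Shokurov \cite{Shokurov79} on which the original classification rests \cite{IP99}. As far as we know, no example without lines has been found, in any characteristic.

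A second question about the index concerns families. Gounelas and Javanpeykar \cite{GJ18} proved that the Picard number is constant in smooth families of Fano varieties in any characteristic, and investigated whether the same holds for the index. Over $\CC$ it does, for topological reasons. In characteristic $p$, the cokernel of the specialization map on N\'eron--Severi groups has no torsion prime to $p$ \cite[Proposition 3.6]{MP12}, so the issue is divisibility by $p$. To our knowledge no jump was known.

In this paper we answer both questions negatively in every positive characteristic, with a single family.

\begin{theorem}\label{main}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $Q>1$ be a power of $p$. There exist an open neighborhood $T$ of $0$ in $\Aa^1_k$ and a smooth projective morphism $\cX\to T$, whose fibers $X_u$, $u\in T(k)$, are Fano varieties of Picard number one, such that:
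\begin{enumerate}
\item $X_0$ has index $Q$;
\item for $u\neq0$, the class $-K_{X_u}$ generates $\Pic(X_u)$ modulo numerical equivalence, so $X_u$ has index one;
\item every $X_u$ has pseudoindex $Q$, and contains no curve, rational or not, of anticanonical degree less than $Q$.
\end{enumerate}
If $k\neq\overline{\FF}_p$, one can moreover find $u\ne0$ such that the anticanonical degree of every curve on $X_u$ is divisible by $Q$.
\end{theorem}

Inseparable morphisms are a well-known source of unusual Fano varieties. We mention the covers of Koll\'ar \cite{Kollar95}, the irregular del Pezzo surfaces of Maddock \cite{Maddock16}, and Totaro's counterexamples to Kodaira vanishing \cite{Totaro19}. The closest construction to ours is the irregular smooth Fano fourfold of Waldron and Witaszek \cite{WW26}, which involves a quotient by a foliation. We also take an inseparable quotient, and we cut away its bad locus by ample hypersurfaces, as in the method of Godeaux and Serre \cite{Serre58}. The jump in divisibility is analogous to the one found by Artin for supersingular K3 surfaces \cite{Artin74}.

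The difficulty is to meet two requirements at once. We need an inseparable quotient of a weighted projective space to which $\cO(1)$ does \emph{not} descend, although it does on a special fiber. We also need the bad locus and the change in the canonical class to stay bounded as the dimension grows, so that smooth complete intersections in the quotient can be Fano. The first requirement is met by the space of unparametrized infinitesimal curves in a matrix algebra, taken up to affine transformations. The reason is that the characters of $GL_q$ have weight divisible by $q$ on scalar matrices, and this obstruction disappears when the algebra degenerates to a commutative one. For the second, we add many variables $x$, whose velocity along the curve has leading term $x^q$.

Our method is specific to positive characteristic. The existence of lines is most often asked over $\CC$, and we do not settle that case.

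\medskip
Section \ref{sec:quotient} constructs the quotient, computes its canonical sheaf, and provides linear systems on it. In Section \ref{sec:bundles} we determine which line bundles descend, first on the special fiber and then on the others. Section \ref{sec:fano} deals with complete intersections and proves Theorem \ref{main}.

\section{Infinitesimal curves in an algebra}\label{sec:quotient}

In this section we define a finite flat equivalence relation on a large open subset of a weighted projective space, depending on a parameter $u$. It comes from moving the base point of an infinitesimal curve. We then establish the properties of the quotient that are needed to apply adjunction and Bertini's theorem.

\subsection{General setting}

Put $q=Q$ if $p$ is odd and $q=2Q$ if $p=2$, so that $q\geq3$. Put $e=q-1$ and $\Lambda=k[u]$. Let $\lambda$ be the linear form on $q\times q$ matrices given by the $(1,1)$ entry, and let $N\subset\Mat_q(k)$ be its kernel. Then
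\[
B=\Lambda\cdot1\oplus(u\Lambda\otimes_kN)\subset\Mat_q(\Lambda)
\]
is a $\Lambda$-subalgebra, free of rank $q^2$. For $m\geq1$ we consider the left $B$-module $M=(\Lambda^q)^{\oplus m}$, with its standard $\Lambda$-basis.

A subscript $u$ or $0$ denotes a closed fiber over $\Aa^1=\Spec\Lambda$. For $u\neq0$ we have $B_u=\Mat_q(k)$. On the other hand $B_0=k\oplus N_0$, where $N_0=\ker\lambda$ satisfies
\begin{equation}\label{eq:B0}
N_0^2=0,\qquad N_0M_0=0.
\end{equation}

For a $\Lambda$-algebra $S$, let $\Delta_S=S[t]/(t^q)$. Since $p$ divides $q$, the derivative $f'$ of $f\in\Delta_S$ is well defined. Moreover $f^q=f(0)^q$ belongs to $S$, and $f$ can be evaluated at any element of $\alpha_q(S)=\{\eps\in S:\eps^q=0\}$. For $x\in M\otimes_\Lambda\Delta_S$ we write $x^{[q]}\in M\otimes_\Lambda S$ for the vector of $q$-th powers of its coordinates.

\begin{definition}
Let $\cD$ be the affine $\Lambda$-scheme whose $S$-points are the pairs $(\Xi,x)$, with $\Xi\in B\otimes_\Lambda\Delta_S$ and $x\in M\otimes_\Lambda\Delta_S$, such that $\Xi'$ is invertible and
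\begin{equation}\label{eq:datum}
\Xi'x-\Xi\,x^{[q]}\in M\otimes_\Lambda S.
\end{equation}
A pair is \emph{normalized} if $\Xi(0)=0$, $\Xi'(0)=1$ and $\lambda(\Xi)=t$.
\end{definition}

Let $G_0$ be the automorphism group scheme of $\Delta_k$. Its $S$-points are the substitutions $t\mapsto\varphi$, with $\varphi(0)^q=0$ and $\varphi'(0)\in S^\times$. By the chain rule $\varphi\mapsto(\varphi')^q$ is a character of $G_0$, so
\[
G=\{(\varphi,c)\in G_0\times\Gm:\ c^{e}=(\varphi')^q\}
\]
is a group scheme. Let $\Aff(B)$ be the group of transformations $\Xi\mapsto a\Xi+b$, with $a\in B^\times$ and $b\in B$. With the appropriate order of composition, $\GG=\Aff(B)\times G$ acts on $\cD$ by
\begin{equation}\label{eq:action}
(a,b,\varphi,c)\cdot(\Xi,x)=\Big(a\,\Xi(\varphi)+b,\ \frac{c}{\varphi'}\,x(\varphi)\Big).
\end{equation}
Indeed, $x^{[q]}$ gets multiplied by $c^q(\varphi')^{-q}=c$. Hence, if $v$ is the constant \eqref{eq:datum} for $(\Xi,x)$, the same expression for the new pair equals $c\,(av-bx^{[q]})$, which is again constant.

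\subsection{Normal forms}

A normalized pair is determined by the coefficients of $\Xi$ and by $x_0=x(0)$:
\begin{equation}\label{eq:normal}
\Xi=t+\sum_{i=2}^{q-1}\xi_it^i,\quad\lambda(\xi_i)=0,\qquad
x=(\Xi')^{-1}\big(x_0+\Xi\,x_0^{[q]}\big).
\end{equation}
These parameters are arbitrary. So the normalized pairs form an affine space $W$ over $\Lambda$, with $qm$ coordinates for $x_0$ and
\[
\nu=(q^2-1)(q-2)
\]
coordinates for $\xi=(\xi_i)$.

For $g=(a,b,\varphi,c)\in\GG(S)$, put $\eps(g)=\varphi(0)$ and $s(g)=c/\varphi'(0)$. The equation of $G$ gives $\varphi'(0)=s(g)^e$ and $c=s(g)^q$. The next lemma is a variant of the usual normalization of jets of curves (compare \cite{Demailly97}).

\begin{lemma}\label{lem:normal}
Given $(\Xi,x)\in\cD(S)$, $\eps\in\alpha_q(S)$ and $s\in S^\times$, there is a unique $g\in\GG(S)$ such that $\eps(g)=\eps$, $s(g)=s$ and $g\cdot(\Xi,x)$ is normalized.
\end{lemma}

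\begin{proof}
We must take $c=s^q$, $a=(s^e\,\Xi'(\eps))^{-1}$ and $b=-a\,\Xi(\eps)$. The element
\[
\lambda\big(a\,\Xi(\eps+t)+b\big)=s^{-e}t+\cdots
\]
of $\Delta_S$ has a unique inverse $\varphi_1=s^et+\cdots$ for composition. The remaining condition says exactly that $\varphi=\eps+\varphi_1$.
\end{proof}

It follows that the stack $[\cD/\GG]$ is the quotient of a groupoid
\begin{equation}\label{eq:groupoid}
W\times\alpha_q\times\Gm\rightrightarrows W.
\end{equation}
The arrows $(w,0,s)$ are given by $(a,b,\varphi,c)=(s^{-e},0,s^et,s^q)$. They define an action of $\Gm$ on $W$, hence a grading of $\cO(W)$, with
\[
\deg x_0=1,\qquad\deg\xi_i=(i-1)e.
\]
Denote by $\tau_\eps(w)$ the target of the arrow $(w,\eps,1)$. Then $\tau_0$ is the identity, the $x_0$-coordinate of $\tau_\eps(w)$ is $x(\eps)$, and $(w,\eps,s)$ has target $s\cdot\tau_\eps(w)$. By the uniqueness in Lemma \ref{lem:normal},
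\[
\tau_{s^{-e}\eps}(s\cdot w)=s\cdot\tau_\eps(w).
\]
We therefore give $\eps$ the degree $-e$. The composition of $(w,\eps,1)$ with $(\tau_\eps(w),\eps',1)$ is an arrow $(w,\eps'',s'')$, where
\[
\eps'',\,s''\in\cO(W)[\eps,\eps']/(\eps^q,\eps'^q)
\]
are homogeneous of degrees $-e$ and $0$.

\begin{definition}\label{def:cocycle}
A \emph{cocycle of weight $j$} is an element $\gamma(w,\eps)\in\cO(W)[\eps]/(\eps^q)$, homogeneous of degree zero, such that $\gamma(w,0)=1$ and
\begin{equation}\label{eq:cocycle}
\gamma(\tau_\eps(w),\eps')\,\gamma(w,\eps)=(s'')^j\,\gamma(w,\eps'').
\end{equation}
We use the same definition on any subscheme of $W$ stable under \eqref{eq:groupoid}.
\end{definition}

These conditions say that the function $s^j\gamma(w,\eps)$ is multiplicative on arrows. A cocycle of weight $j$ is thus the same as a line bundle on $[\cD/\GG]$, together with an isomorphism between $\cO(j)$ and its pull-back to $[W/\Gm]$. For example, $\gamma=1$ is a cocycle of weight $q$. It corresponds to the character $c$ of $\GG$, and we call $A$ the associated line bundle.

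\subsection{The quotient and its canonical sheaf}

Let $P$ be the weighted projective space over $\Lambda$ associated to $W$. By \eqref{eq:normal},
\[
x'(0)=x_0^{[q]}-2\xi_2x_0.
\]
Let $W^\circ\subset W$ be the open subset where $x_0\wedge x'(0)\neq0$. It is $\Gm$-stable, hence stable under the groupoid, as $\alpha_q$ is infinitesimal. The action of $\Gm$ on it is free, so $P^\circ=W^\circ/\Gm\subset P$ is smooth over $\Lambda$.

For fixed $u$, $\xi$ and $\mu\in k$, the equation $x_0^{[q]}-2\xi_2x_0=\mu x_0$ has finitely many solutions. Hence $W\setminus W^\circ$ has codimension at least $qm-1\geq2$ in each fiber. In particular, the sections of $\cO(d)$ on $P^\circ$ are the polynomials of degree $d$.

\begin{proposition}\label{prop:quotient}
The quotient of $W^\circ$ by \eqref{eq:groupoid} is a separated scheme $Z$, smooth over $\Lambda$, whose formation commutes with base change. The morphism $\pi:P^\circ\to Z$ is finite, flat and purely inseparable of degree $q$. Moreover
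\[
\omega_\pi\simeq\cO(-e^2),\qquad\pi^*\omega_{Z/\Lambda}\simeq\cO(-\kappa),
\]
where $\kappa=qm+\frac12e^2q(q^2-2q-1)$. One has $\kappa\equiv Q\pmod q$.
\end{proposition}

\begin{proof}
Let $R=(W^\circ\times\alpha_q)/\Gm$, with the maps $p_1,p_2:R\to P^\circ$ induced by $w$ and $\tau_\eps(w)$. The map $p_1$ is finite and flat, with
\begin{equation}\label{eq:R}
p_{1*}\cO_R=\bigoplus_{i=0}^{e}\cO(ie)\,\eps^i.
\end{equation}
We claim that $(p_1,p_2)$ is a monomorphism. Locally on $W^\circ$, some ratio $\psi(t)$ of two coordinates of $x(t)$ is defined and has $\psi'(0)$ invertible. If $\tau_\eps(w)$ and $\tau_{\eps'}(w)$ have the same image in $P^\circ$, then $\psi(\eps)=\psi(\eps')$. Since $\eps$ and $\eps'$ are nilpotent, $\psi(\eps)-\psi(\eps')$ is a unit multiple of $\eps-\eps'$. Hence $\eps=\eps'$, which proves the claim.

So $R$ is a finite flat equivalence relation, whose classes are set-theoretically points. By \cite[Expos\'e V, Th\'eor\`eme 4.1]{SGA3}, its fppf quotient is a scheme $Z$, the morphism $\pi$ is finite and flat, and $R=P^\circ\times_ZP^\circ$. Separatedness and smoothness over $\Lambda$ descend from $P^\circ$ to $Z$.

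By flat base change $p_2^*\omega_\pi\simeq\omega_{p_1}$. Restricting to the diagonal $\{\eps=0\}$ identifies $\omega_\pi$ with the quotient of $(p_{1*}\cO_R)^\vee$ by the image of $\eps$. By \eqref{eq:R} this is the dual of $\cO(e^2)$.

The sum of the weights of $P$ is
\[
qm+(q^2-1)\sum_{i=2}^{q-1}(i-1)e=qm+\tfrac12(q^2-1)(q-2)e^2.
\]
Since $\omega_{P^\circ/\Lambda}\simeq\pi^*\omega_{Z/\Lambda}\otimes\omega_\pi$, we obtain $\kappa$ by subtracting $e^2$. If $p$ is odd, then $e$ is even and $q$ divides $\kappa$. If $p=2$, then $e^2(q^2-2q-1)$ is odd and $\kappa\equiv q/2\pmod q$.
\end{proof}

\begin{example}
Let $p=q=3$ and $u=1$, so that $\Xi=t+\xi t^2$. Then $Z_1$ is the quotient by the rank one foliation generated by the derivation $\partial$ given by
\[
\partial x_0=x_0^{[3]}+\xi x_0,\qquad\partial\xi=\xi^2-\lambda(\xi^2)\cdot1.
\]
A direct computation gives $\partial^3=\lambda(\xi^2)\,\partial+\lambda(\xi^3)\,\theta$, where $\theta$ is the Euler derivation. Because of the last term, the foliation is $p$-closed on $P_1$ but not on $W_1$.
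\end{example}

\subsection{Linear systems on the quotient}

If $q$ divides $d$, the sections of $A^{d/q}$ on $Z$ are the polynomials $F$ of degree $d$ such that $F(\tau_\eps(w))=F(w)$. We call them \emph{invariants}. Every $q$-th power is an invariant, but $q$-th powers are of no use in Bertini's theorem. The trace map provides enough other invariants, in a degree that does not depend on $m$.

\begin{lemma}\label{lem:jets}
Let $d\geq2q^3$ be a multiple of $q$. For every closed point $z\in Z_0$, the restriction map
\[
\HHH^0(Z,A^{d/q})\longrightarrow A^{d/q}\otimes\cO_{Z_0,z}/\fm_z^2
\]
is surjective.
\end{lemma}

\begin{proof}
The trace $\pi_*\omega_\pi\to\cO_Z$ is dual to the locally split inclusion $\cO_Z\to\pi_*\cO_{P^\circ}$, so it is surjective. By Proposition \ref{prop:quotient} it gives an $\cO_Z$-linear surjection
\[
\pi_*\cO(d-e^2)\longrightarrow A^{d/q}.
\]
Let $y$ be the point of $P_0^\circ$ over $z$, with local ring $(\cO_y,\fm_y)$. It is enough to show that the polynomials of degree $d-e^2$ surject onto $\cO(d-e^2)\otimes\cO_y/\fm_z^2\cO_y$.

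The ring $\cO_y/\fm_z\cO_y$ has length $q$, so $\fm_y^{2q}\subset\fm_z^2\cO_y$. Consider an affine chart around $y$ in which a coordinate of $x_0$ is set to $1$. Then $\cO_y/\fm_y^{2q}$ is spanned by monomials of ordinary degree less than $2q$. Their weighted degree is at most $(2q-1)(q-2)e\leq d-e^2$, so each of them can be homogenized to degree $d-e^2$.
\end{proof}

\section{Descent of line bundles}\label{sec:bundles}

In this section we compare the two kinds of fibers. For $u=0$ the groupoid comes from a group action, and $\cO(1)$ descends. For $u\neq0$ we prove that $\cO(j)$ can descend only if $Q$ divides $j$.

\subsection{The special fiber}

\begin{proposition}\label{prop:special}
There is a line bundle $H$ on $Z_0$ such that
\[
\pi^*H\simeq\cO(1),\qquad A|_{Z_0}\simeq H^{q},\qquad\omega_{Z_0}\simeq H^{-\kappa}.
\]
\end{proposition}

\begin{proof}
Write $\Xi=t+\xi(t)$. By \eqref{eq:B0} and \eqref{eq:normal} we have $x(t)=x_0+tx_0^{[q]}$, and
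\[
\Xi'(\eps)^{-1}\big(\Xi(t+\eps)-\Xi(\eps)\big)=t+\xi(t+\eps)-\xi(\eps)-t\,\xi'(\eps)
\]
is already normalized. Therefore
\[
\tau_\eps(\xi,x_0)=\big(\xi(t+\eps)-\xi(\eps)-t\,\xi'(\eps),\ x_0+\eps x_0^{[q]}\big),
\]
and the arrow $(w,\eps,s)$ has $\varphi=\eps+s^et$, independently of $w$. So over $u=0$ the groupoid \eqref{eq:groupoid} is the action groupoid of a semidirect product $K=\alpha_q\rtimes\Gm$, and $W_0^\circ\to Z_0$ is a $K$-torsor. Let $H$ be the line bundle associated to the character $s$ of $K$. The first two isomorphisms are clear.

The Jacobian matrix of $\tau_\eps$ is unipotent and triangular on the coordinates $\xi$, and is the identity on the coordinates $x_0$. The standard volume form of $W_0$ is thus a semi-invariant of $K$. In other words, $\omega_{W_0}$ is equivariantly the trivial bundle twisted by a character. The same holds for the relative dualizing sheaf of any $K$-torsor, since it is pulled back from that of the universal torsor $\Spec k\to BK$. Hence $\omega_{Z_0}$ is associated to a character of $K$. As $\alpha_q$ has no non-trivial character, $\omega_{Z_0}$ is a power of $H$. Its exponent is given by Proposition \ref{prop:quotient}.
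\end{proof}

\subsection{Unparametrized curves in the matrix algebra}

We now fix $u\neq0$. The closed subscheme of $\cD_u$ defined by $x=0$ is $\GG$-stable. It is the smooth irreducible variety
\[
J=\{\Xi\in\Mat_q(k)[t]/(t^q):\ \det\Xi'(0)\neq0\}.
\]
The function $\vartheta=\lambda(\Xi')^q$ on $J$ is a semi-invariant of $G_0$, for the character $(\varphi')^q$.

\begin{lemma}\label{lem:curves}
There is a $G_0$-torsor $J\to\cC$, with $\cC$ smooth and irreducible. The Picard group of $\cC$ is generated by the prime divisor $D$ that is the image of $\{\lambda(\Xi'(0))=0\}$. If $\cN$ is the line bundle on $\cC$ of which $\vartheta$ is a section, then
\[
\operatorname{div}(\vartheta)=\frac qQ\,D.
\]
\end{lemma}

\begin{proof}
For a matrix entry $\mu$, let $J_\mu$ be the open subset where $\mu(\Xi'(0))\neq0$. These subsets are $G_0$-stable and cover $J$. For $\Xi\in J_\mu(S)$, put $y=\mu(\Xi)$ and $\beta=y^q\in S$. Then $\Delta_S=S[y]/(y^q-\beta)$, so each other entry of $\Xi$ can be written uniquely as
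\[
f(y)=\sum_{i=0}^{q-1}f_iy^i,\qquad f_i\in S.
\]
The functions $\beta$ and $f_i$ are $G_0$-invariant. Two points with the same invariants differ by a unique element of $G_0(S)$, the one that carries one $y$ to the other. Conversely, any values of the invariants are realized after adjoining a $q$-th root of $\beta$, subject only to the open condition $\det\Xi'(0)\neq0$. So $J_\mu$ is a $G_0$-torsor over an open subset $\cC_\mu$ of an affine space, and these quotients glue to give $\cC$.

The subset $D=\cC\setminus\cC_\lambda$ is irreducible, being the image of a non-empty open subset of a hyperplane. It generates $\Pic(\cC)$, since $\Pic(\cC_\lambda)=0$.

To find the multiplicity of $\vartheta$, take $\mu\neq\lambda$, so that $D$ meets $\cC_\mu$, and write $\lambda(\Xi)=f(y)$. In the trivialization of $\cN$ given by $(y')^q$, the section $\vartheta$ is
\[
f'(y)^q=\sum_{i=1}^{q-1}i\,f_i^q\beta^{i-1}.
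\]
If $p$ is odd, this is $f_1^Q+(2f_2^Q\beta+\cdots)$. If $p=2$, it is the square of $f_1^Q+(f_3^Q\beta+\cdots)$. In both cases the polynomial in parentheses does not involve $f_1$ and is not a $p$-th power. Its sum with $f_1^Q$ is therefore irreducible, and the formula follows.
\end{proof}

The following statement is the key point of the construction.

\begin{proposition}\label{prop:general}
If $u\neq0$, the weight of any cocycle on $W_u$ is divisible by $Q$.
\end{proposition}

\begin{proof}
A cocycle of weight $j$ gives a line bundle on $[\cD_u/\GG_u]$, and by restriction a $\GG_u$-linearized line bundle $\cL$ on $J$. The elements $(s^{-e},0,s^et,s^q)$ fix the point $\Xi=t$, and act on the fiber of $\cL$ at this point by $s^{\pm j}$. The sign depends on conventions and plays no role.

The morphism $G\to G_0$ is faithfully flat, and its kernel $\mu_e$ acts trivially on $J$, hence on $\cL^{e}$. So $\cL^e$ descends to a line bundle $\cM$ on $\cC$, linearized for $GL_q\subset\Aff(B_u)$. The bundle $\cN$ is also $GL_q$-linearized, being associated to a character of $G_0$.

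Let $o\in\cC$ be the image of $\Xi=t$. It is fixed by the scalar matrices, because a scalar $a$ combined with the substitution $\varphi=a^{-1}t$ fixes $\Xi=t$. Writing $a=s^{-e}$, we see that $a$ acts on $\cM_o$ by $a^{\pm j}$. It acts on $\cN_o$ by $a^{\pm q}$, since $(\varphi')^q=a^{-q}$.

By Lemma \ref{lem:curves} there are an integer $n$ and an isomorphism of line bundles
\[
\cM^{q/Q}\simeq\cN^{n}.
\]
The two linearizations differ by a unit on $GL_q\times\cC$ that equals $1$ on $\{1\}\times\cC$. By Rosenlicht's lemma \cite{Rosenlicht61}, a unit on a product of irreducible varieties is a product of units on the factors. So this unit is a power of the determinant, whose weight on scalar matrices is a multiple of $q$. Comparing the weights at $o$, we find that $q$ divides $jq/Q$. Thus $Q$ divides $j$.
\end{proof}

\section{Fano complete intersections}\label{sec:fano}

In this section we cut $Z$ by a number of hypersurfaces that does not depend on $m$, and obtain a smooth projective family. The degrees are large enough for every cocycle on a fiber to extend to the ambient space. Theorem \ref{main} then follows from the results of Section \ref{sec:bundles}.

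\subsection{Construction of the family}

Fix a multiple $d\geq2q^3$ of $q$, such that $d/q$ is divisible by all the weights of $P$. This choice is independent of $m$. Put
\[
d_1=\cdots=d_{\nu+1}=d,\qquad d_{\nu+2}=\kappa-(\nu+1)d-Q.
\]
By Proposition \ref{prop:quotient}, $q$ divides $d_{\nu+2}$. Since $\kappa-qm$ does not depend on $m$, we can choose $m$ so large that
\begin{equation}\label{eq:large}
d_{\nu+2}\geq2q^3,\qquad\sum_i(d_i+1)\leq2(qm-2).
\end{equation}
Let $F_i$ be invariants of degrees $d_i$, whose restrictions to $u=0$ are general. Denote by $\cX\subset Z$ and $\cY\subset P$ their zero schemes, so that $\cY\cap P^\circ=\pi^{-1}(\cX)$.

\begin{proposition}\label{prop:family}
Over an open neighborhood $T$ of $0\in\Aa^1$, the scheme $\cY$ is contained in $P^\circ$, and $\cX$ is smooth and projective. Its fibers $X_u$ are Fano varieties of dimension $qm-3$ and Picard number one. Moreover $\Pic(Y_u)=\ZZ\cdot\cO(1)$, and
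\begin{equation}\label{eq:K}
\pi^*\omega_{X_u}^{-1}\simeq\cO_{Y_u}(Q).
\end{equation}
\end{proposition}

\begin{proof}
The complement of $P_0^\circ$ in $P_0$ is defined by $x_0\wedge x_0^{[q]}=0$. This means that $x_0$ is a multiple of a vector with coordinates in $\FF_q$, so the complement has dimension $\nu$. The invariants of degree $d$ include the $q$-th powers of all polynomials of degree $d/q$, hence have no common zero on $P_0$. Therefore $\nu+1$ general ones have no common zero outside $P_0^\circ$, and $Y_0\subset P_0^\circ$.

By Lemma \ref{lem:jets}, each of our linear systems generates first-order jets at every point of the smooth variety $Z_0$. The usual dimension count in the proof of Bertini's theorem then shows that $X_0$ is smooth of codimension $\nu+2$. So $\cX\to\Aa^1$ is smooth along $X_0$, of relative dimension $qm-3$.

Since $\cY$ is proper over $\Aa^1$, there is a neighborhood $T$ of $0$ over which $\cY\subset P^\circ$ and $\cX$ is smooth of this relative dimension. Over $T$ the morphism $\cY\to\cX$ is finite and surjective. Hence $\cX$ is proper and $A$ is relatively ample. Adjunction gives \eqref{eq:K}, because $\kappa-\sum d_i=Q$. In particular $-K_{X_u}$ is ample.

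The graded ring $S_u=\cO(W_u)/(F_1,\dots,F_{\nu+2})$ is a complete intersection of dimension $qm-2\geq4$. Its punctured spectrum $Y_u^*=\Spec S_u\setminus\{0\}$ is a $\Gm$-torsor over $Y_u$, and $\cO(Y_u^*)=S_u$. So $Y_u$ and $X_u$ are connected. By Grothendieck's theorem \cite[Expos\'e XI, Th\'eor\`eme 3.13]{SGA2}, a complete intersection local ring of dimension at least four is parafactorial, whatever its singularities. For a line bundle $\cL$ on $Y_u$, the graded module $\bigoplus_j\HHH^0(Y_u,\cL(j))$ thus becomes free of rank one after localization at the vertex. It is then graded free, so $\cL\simeq\cO(j)$ for some $j$. Finally $X_u$ has Picard number one, since $Y_u\to X_u$ is finite and surjective.
\end{proof}

\subsection{The index}

\begin{proposition}\label{prop:index}
The variety $X_0$ has index $Q$. For $u\in T(k)$ different from $0$, the image of $\pi^*:\Pic(X_u)\to\Pic(Y_u)=\ZZ$ is $Q\ZZ$, and $-K_{X_u}$ generates $\Pic(X_u)$ modulo numerical equivalence.
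\end{proposition}

\begin{proof}
By Proposition \ref{prop:special} and adjunction, $\omega_{X_0}^{-1}\simeq H^{Q}|_{X_0}$. By \eqref{eq:K} the index of $X_0$ divides $Q$, so it equals $Q$.

Let $u\neq0$, and let $\cL$ be a line bundle on $X_u$ with $\pi^*\cL\simeq\cO(j)$. The variety $X_u$ is the quotient of $Y_u^*$ by the groupoid \eqref{eq:groupoid}. So $\cL$ defines a cocycle of weight $j$ on $Y_u^*$, say
\[
\gamma=1+\sum_{i=1}^{e}\gamma_i\eps^i,\qquad\gamma_i\in S_u,\quad\deg\gamma_i=ie.
\]
All the $d_i$ are greater than $2e^2$, so $\cO(W_u)\to S_u$ is bijective in degrees at most $2e^2$. In particular $\gamma$ lifts uniquely to an element $\tilde\gamma$ of degree zero in $\cO(W_u)[\eps]/(\eps^q)$.

Consider the difference of the two sides of \eqref{eq:cocycle} for $\tilde\gamma$. It is homogeneous of degree zero in $\cO(W_u)[\eps,\eps']/(\eps^q,\eps'^q)$. Its coefficient of $\eps^i\eps'^{\,l}$ therefore has degree $(i+l)e\leq2e^2$. This coefficient vanishes in $S_u$, hence also in $\cO(W_u)$. So $\tilde\gamma$ is a cocycle of weight $j$ on the whole of $W_u$, and $Q$ divides $j$ by Proposition \ref{prop:general}.

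By \eqref{eq:K}, the bundles $\cL$ and $\omega_{X_u}^{-j/Q}$ have the same pull-back to $Y_u$. They are thus numerically equivalent.
\end{proof}

\subsection{Degrees of curves}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{prop:family} and \ref{prop:index}, only the assertions about curves remain. Degrees are taken with respect to the anticanonical class.

Let $n>0$ be an integer not divisible by $Q$. Embed $\cX$ in a projective space over $T$ by a multiple of $-K_{\cX/T}$. The integral curves of degree $n$ in the fibers have bounded arithmetic genus, hence only finitely many Hilbert polynomials. The corresponding relative Hilbert scheme is proper over $T$. Its fiber over $0$ is empty, since the degree of every one-cycle on $X_0$ is divisible by $Q$. Its image is therefore a finite subset $T_n\subset T\setminus\{0\}$.

After removing $T_1,\dots,T_{Q-1}$ from $T$, no fiber contains a curve of degree less than $Q$. On the other hand, $Y_u\cap\{\xi=0\}$ is defined in the ordinary projective space $\PP^{qm-1}$ by equations of degrees $d_i$. By the second inequality of \eqref{eq:large}, it contains a line \cite[Th\'eor\`eme 2.1]{DM98}. By \eqref{eq:K}, the image of this line in $X_u$ is a rational curve of degree at most $Q$. So the pseudoindex of $X_u$ is exactly $Q$.

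Finally, suppose that $k\neq\overline{\FF}_p$. Carry out the construction over $\overline{\FF}_p$, and extend scalars to $k$. All the sets $T_n$ then consist of $\overline{\FF}_p$-points. Any $u\in k\setminus\overline{\FF}_p$ belongs to $T(k)$ and to none of the $T_n$, so every curve on $X_u$ has degree divisible by $Q$.
\end{proof}

\begin{remark}
For the last varieties $X=X_u$, the map from one-cycles to $\Hom(\Pic(X),\ZZ)$ has cokernel $\ZZ/Q$. For a complex Fano manifold, the surjectivity of this map is a consequence of the integral Hodge conjecture for one-cycles. Voisin \cite{Voisin13} showed that, for rationally connected manifolds, the latter follows from the Tate conjecture for surfaces over finite fields. So this form of the phenomenon is not expected in characteristic zero.
\end{remark}

\begin{remark}
The proof gives examples of dimension $qm-3$ for all sufficiently large $m$. We have not tried to optimize the bounds. For $p=Q=3$ one has $\nu=8$ and $\kappa=3m+12$, and one can take $d=54$ and $m=177$, which gives dimension $528$.
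\end{remark}

\medskip\noindent{\sc Problem}. Find the least dimension in which a smooth Fano variety of Picard number one can fail to contain a line, and decide whether such a variety can be separably rationally connected.

\end{document}
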